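\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^n}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\begin{document}

\title{The minimal time of uniform controllability\\ for generic advection-diffusion problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the null controllability of an advection-diffusion equation with vanishing viscosity in dimension $n\ge2$. For a generic smooth time-dependent velocity field, we determine the exponential growth rate of the control cost and the minimal time of uniform controllability. Both are given by an obstacle problem in which the viscosity does not appear, and both are reached by local Carleman estimates. We deduce that the minimal time generically exceeds that of the inviscid equation, and that uniform controllability generically fails, in every time, as soon as the field is less than Lipschitz.
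\end{abstract}

\tableofcontents

\section*{Introduction}

\paragraph{Advection-diffusion problem with small viscosity}

A substance which is carried by a flow and diffuses slowly, such as a pollutant in a river, obeys an advection-diffusion equation with a small parameter $\e>0$. We want to know how much time is needed to remove it with a control that stays bounded as $\e\to0$.

Let $n\ge2$ and $\T=\R^n/(2\pi\mathbb Z)^n$. We fix a nonempty open set $\omega\subset\T$ with smooth boundary and $\overline\omega\ne\T$. The velocity $b$ belongs to the Fr\'echet space $\B=C^\infty(\R\times\T;\R^n)$. The control system is
\[
(S_v)\quad\left\{\begin{array}{ll}
u_t+\dv(bu)-\e\Delta u=v1_\omega&\text{in }(0,T)\times\T,\\
u(0,\cdot)=u_0&\text{in }\T,
\end{array}\right.
\]
and its adjoint is
\[
(S')\quad\left\{\begin{array}{ll}
P\varphi:=\varphi_t+b\cdot\nabla\varphi+\e\Delta\varphi=0&\text{in }(0,T)\times\T,\\
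\varphi(T,\cdot)=\varphi_T&\text{in }\T.
\end{array}\right.
\]
By duality (see \cite{DR}), the $L^2$ cost of driving $(S_v)$ to $u(T)=0$ is the best constant $C_{obs}(b,\e,T,\omega)$ in
\begin{equation}\label{OI}
\|\varphi(0,\cdot)\|_{L^2(\T)}\le C_{obs}\|\varphi\|_{L^2((0,T)\times\omega)}\qquad\forall\varphi_T\in L^2(\T).
\end{equation}
We compare two times. The \emph{minimal time of uniform controllability} $T_{unif}(b)$ is the infimum of the $T$ such that $C_{obs}(b,\e,T,\omega')$ stays bounded as $\e\to0$, for every open $\omega'\supset\overline\omega$. The \emph{inviscid time} $T_0(b)$ is the supremum of the $t$ such that some trajectory $\dot\gamma=b(\cdot,\gamma)$ avoids $\overline\omega$ on $[0,t]$.

The question goes back to Coron and Guerrero \cite{CG}, for a constant speed on an interval. Cornilleau and Guerrero \cite{CoG} proved uniform controllability in large time with artificial boundary conditions (see \cite{CoG2} for higher dimensions). They asked for the minimal time, named the inviscid time as the natural candidate, and doubted that Carleman estimates could reach it. For the problem of \cite{CG} with unit speed and length $L$, Koike and Laheurte \cite{KL} recently found the exact values $2L$ and $(2+2\sqrt2)L$, according to the direction of the flow. Their proof uses the explicit spectrum.

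Much less is known for general flows. Guerrero and Lebeau \cite{GL} treated Lipschitz time-dependent fields in any dimension. They proved uniform controllability after a large unspecified multiple of the inviscid time, and left open the minimal time and its link with the inviscid one (see \cite{EBBM} for other boundary conditions). Laurent and L\'eautaud \cite{LL,LL2} gave bounds for gradient flows, with examples in which the two times are far apart. To our knowledge, no formula for the minimal time was available for variable fields in dimension $n\ge2$.

\paragraph{Main results}

For a smooth real function $\psi(t,x)$ we set $V=b+2\nabla\psi$, $X=\partial_t+V\cdot\nabla$ and
\[
H[\psi]=\psi_t+b\cdot\nabla\psi+|\nabla\psi|^2,\qquad
Q[\psi]=XH[\psi]+2\lambda_+(DV)\,H[\psi],
\]
where $\lambda_+(M)=\max_{|e|=1}Me\cdot e$.

\begin{definition}
Let $I$ be an open interval. An upper semicontinuous function $\Phi:I\times\T\to[0,\infty)$ is a \emph{subsolution} if $H[\psi]\ge0$ and $Q[\psi]\ge0$ at every point where a smooth $\psi$ touches $\Phi$ from above. We denote by $\mathcal S_b(T)$ the set of subsolutions on $(0,T)\times\T$ which vanish on $(0,T)\times\omega$ and are bounded on $(0,T')\times\T$ for each $T'<T$. We put
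\[
R_b(T)=\sup_{\Phi\in\mathcal S_b(T)}\ \liminf_{t\downarrow0}\ \max_{x}\Phi(t,x),\qquad
T_*(b)=\inf\{T>0:\ R_b(T)=0\}.
\]
\end{definition}

The function $R_b$ is nonnegative and nonincreasing. We call a property \emph{generic} if it holds on a countable intersection of dense open sets. The main theorem of the paper is the following.

\begin{theorem}\label{main}\mbox{}
\begin{itemize}
\item For every $b\in\B$ and $T>0$,
\begin{equation}\label{rate}
\limsup_{(b',\e)\to(b,0)}\e\log C_{obs}(b',\e,T,\omega)=R_b(T).
\end{equation}
Moreover $T_{unif}(b)\le T_*(b)$.
\item Given $T>0$, a generic $b\in\B$ satisfies
\[
\limsup_{\e\to0}\e\log C_{obs}(b,\e,T,\omega)=R_b(T).
\]
\item A generic $b\in\B$ satisfies $T_{unif}(b)=T_*(b)$. For such a field and every $T<T_*(b)$, the cost from some neighbourhood of $\overline\omega$ grows exponentially in $1/\e$ along a sequence $\e\to0$.
\end{itemize}
\end{theorem}

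\begin{remark}
If $e^{S/\e}$ solves $(S')$ to leading order, then $\psi=\re S$ satisfies $H[\psi]=|\nabla\im S|^2$ and $Q[\psi]\ge0$. In the opposite direction, ``$H[\psi]<0$ or $Q[\psi]<0$'' is H\"ormander's condition for a Carleman estimate with weight $e^{-\psi/\e}$. The theorem says that, generically, nothing lies between these two mechanisms.
\end{remark}

\begin{remark}
For an individual field, for instance a steady or incompressible one, we only obtain the upper bounds. The blow-up is proved along a sequence of viscosities. The geometry closest to \cite{CoG} is the one where $\omega$ is the complement of a strip, so that both faces are controlled.
\end{remark}

The formula allows us to compare the two times in every geometry.

\begin{theorem}\label{gap}
For every $b\in\B$ we have $T_*(b)\ge T_0(b)$, with strict inequality if $T_0(b)<\infty$. Hence, for a generic field, $T_{unif}(b)>T_0(b)$ whenever $T_0(b)$ is finite.

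On the other hand, $T_*(b)<\infty$ if $b$ and $db$ are bounded and there is a smooth $\varrho$, with $\varrho$ and $\nabla\varrho$ bounded, such that $\varrho_t+b\cdot\nabla\varrho\le-1$ for $x\notin\omega$.
\end{theorem}

It also shows that the Lipschitz regularity assumed in \cite{GL} cannot be lowered for $(S_v)$. Let $\mu$ be a concave increasing modulus of continuity with $\mu(r)/r\to\infty$ as $r\to0$. Let $\B_\mu$ be the completion of $\B$ for the seminorms $\|b\|_{C^\mu}+\|\dv b\|_{C^k}$ on $[-k,k]\times\T$, $k\ge1$.

\begin{theorem}\label{rough}
A generic $b\in\B_\mu$ satisfies $\limsup_{\e\to0}\e\log C_{obs}(b,\e,T,\omega)=+\infty$ for all $T>0$ and all $\omega$.
\end{theorem}

\begin{remark}
Take $\mu(r)=r\log(1/r)$ near $0$. We obtain fields which are arbitrarily close to a uniform flow across a strip, have smooth divergence and a unique flow, and carry every particle into $\omega$ in bounded time. They are not uniformly controllable in any time.
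\end{remark}

Several ideas come from other subjects. The role of pseudoconvexity and of complex phases is due to H\"ormander \cite{Ho}. Gluing such phases and absorbing the error in a coefficient is the method of the non-uniqueness theorems, see \cite{Al}. In control theory, Meshkov's construction of this type was used in \cite{DZZ} to bound costs from below. Upper limits, sup-convolutions and Perron's method are taken from the theory of viscosity solutions \cite{CIL}. Piecewise smooth approximation has a precedent in Bungart's work \cite{Bu} on $q$-plurisubharmonic functions.

Section 1 shows that any subsolution can be approximated by piecewise smooth strict ones. Section 2 proves that solutions of $(S')$ produce subsolutions, and that conversely a piecewise smooth subsolution produces a solution of $(S')$ for a nearby field. The three theorems are proved in Section 3.

\medskip
\noindent\textbf{Notations:} We write $z=(t,x)$. The symbols $\nabla,D,\Delta$ act on $x$, while $d,d^2$ act on all variables. We identify $\R^n$ with $\{0\}\times\R^n$, and a vector $a$ with the derivation $\partial_a$; thus $X=(1,V)$. A real quadratic form $Y$ acts on complex vectors by $Y[a]=Y[\re a]+Y[\im a]$. We say that $\psi$ touches $\Phi$ from above at $z$ if $\psi\ge\Phi$ near $z$, with equality at $z$. Finally, $A\lesssim B$ means $A\le CB$ with $C$ independent of $\e$.

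\section{Basic properties of solutions and subsolutions}

\subsection{Adjoint problem}

By density, it is enough to consider smooth $\varphi_T$ in \eqref{OI}. The solution $\varphi$ extends to all $t\le T$. For $t\le t'$ in a bounded interval and any smooth $w$, the energy estimate and the maximum principle give
\begin{equation}\label{energy}
\|\varphi(t)\|_{L^2}\lesssim\|\varphi(t')\|_{L^2},\qquad
\|w(t)\|_\infty\le\|w(t')\|_\infty+\int_t^{t'}\|Pw\|_\infty .
\end{equation}
Interior parabolic regularity, after a dilation of $z$ by $1/\e$, gives
\begin{equation}\label{interior}
|\varphi(z)|+\e|\nabla\varphi(z)|\lesssim\e^{-(n+1)/2}\|\varphi\|_{L^2(B(z,\e))}.
\end{equation}
The constants are locally uniform in $b$.

The cost is nonincreasing in $T$ and $\omega$. The solution $\varphi=1$ bounds it from below by a positive constant. It is lower semicontinuous in $b$ for locally uniform convergence, because \eqref{OI} passes to the limit.

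\subsection{Subsolutions}

For every vector $a$,
\begin{equation}\label{dH}
\partial_aH[\psi]=d^2\psi(a,X)+\partial_ab\cdot\nabla\psi .
\end{equation}
Therefore, where $H=H[\psi]\ge0$,
\begin{equation}\label{Q}
Q[\psi]=\max_{|e|=1}\big\{d^2\psi[Z]+\partial_Xb\cdot\nabla\psi+2H\,Db\,e\cdot e\big\},\qquad Z=X+2i\sqrt H\,e .
\end{equation}
This expression is nondecreasing in $d^2\psi$.

We call a smooth function \emph{strict} at a point if $H>0$ and $Q>0$ there. This property is stable under $C^1$-small changes of $b$. A function which is locally a maximum of finitely many subsolutions, constants and strict functions is a subsolution, provided it is nonnegative. We also use the scaling
\begin{equation}\label{scaling}
\Phi\mapsto\ell\,\Phi(t_0+\ell t,x),\qquad b\mapsto\ell\,b(t_0+\ell t,x)\qquad(\ell>0),
\end{equation}
which multiplies $H$ by $\ell^2$ and $Q$ by $\ell^3$.

\begin{lemma}\label{barrier}
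Let $\Phi$ be a subsolution on $I\times\T$ which vanishes on $I\times\omega$, and let $J=[t_0-a,t_0+a]\subset I$. Then $\Phi(t_0,x)\le C\dist(x,\omega)$, where $C$ depends only on $a$, $\omega$ and a bound for $b$ in $C^1(J\times\T)$. If $b=0$ and $I=\R$, then $\Phi=0$.
\end{lemma}

\begin{proof}
Let $B(x_0,r)\subset\omega$ and $r/2<r'<r$. Put $\rho=\dist(x,x_0)$, $\alpha=r'^{-2}-\rho^{-2}$ and $\beta=(1-(t-t_0)^2/a^2)^{-1}$. On $\{\rho\ge r'\}$, consider $\psi=\beta(\Lambda\alpha+1)-1\ge0$.

If $\Phi-\psi$ is positive somewhere, it has a positive maximum at an interior point, since $\Phi=0$ on $\omega$ and $\psi\to\infty$ at the ends of $J$. Near that point we replace $\rho$ by the Euclidean distance to a nearest lift of $x_0$. This makes $\psi$ smooth and preserves the maximum. As $|\beta'|\lesssim\beta^2$ and $|\beta''|\lesssim\beta^3$, we find for $\Lambda$ large
\[
Q[\psi]=4\Lambda^3\beta^3\big(D^2\alpha[\nabla\alpha]+|\nabla\alpha|^2\lambda_+(D^2\alpha)\big)+O(\Lambda^2\beta^3)
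=-64\Lambda^3\beta^3\rho^{-10}+O(\Lambda^2\beta^3)<0 .
\]
This is a contradiction, so $\Phi(t_0,\cdot)\le\Lambda\alpha$ for $\rho\ge r'$. We let $r'\to r$ and use the uniform interior ball property of $\omega$. For the last assertion, apply the bound after the scaling \eqref{scaling} and let $\ell\to\infty$.
\end{proof}

\subsection{Regularization}

The usual sup-convolution does not preserve our two inequalities when $b$ is variable. We use instead the action
\[
\A(z,z')=\min\Big\{\tfrac14\int_t^{t'}|\dot\gamma-b(\cdot,\gamma)|^2:\ \gamma(t)=x,\ \gamma(t')=x'\Big\},
\]
computed in $\R^n$, over a time which depends on the value of the function itself.

For $\tau=t'-t>0$ small and $|x'-x|\le1$, the function $\A$ is smooth. With $p=-\nabla_x\A$ and $p'=\nabla_{x'}\A$, it satisfies (see Appendix A)
\begin{gather}
\A_t-b(z)\cdot p=|p|^2,\qquad \A_{t'}+b(z')\cdot p'+|p'|^2=0,\label{A1}\\
\tau|p|^2\le2\A,\qquad |z'-z|\le C\tau(1+|p|),\label{A2}\\
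d^2\A[(\xi,\xi')]\le\frac3{5\tau}|\xi'-\xi|^2+C\tau(1+|p|)(|\xi|^2+|\xi'|^2)\qquad(\xi,\xi'\in\mathbb C^n).\label{A3}
\end{gather}
Put $X_0=(1,b(z)+2p)$ and $X'=(1,b(z')+2p')$. Differentiating \eqref{A1} gives
\begin{equation}\label{A4}
d^2\A\big((X_0,0),(a,a')\big)=\partial_ab(z)\cdot p,\qquad
d^2\A\big((0,X'),(a,a')\big)=-\partial_{a'}b(z')\cdot p'.
\end{equation}

\begin{proposition}\label{reg}
Let $\Phi$ be a bounded subsolution on $(t_0,t_1)\times\T$ and let $\delta>0$. There is a Lipschitz subsolution $\tilde\Phi$ on $(t_0,t_1-\delta)\times\T$ such that:
\begin{itemize}
\item[(i)] $\tilde\Phi(z)\le\sup_{|z'-z|<\delta}\Phi(z')$;
\item[(ii)] $\Phi(z')\le\sup_{|z-z'|<\delta}\tilde\Phi(z)$ if $t_0+\delta<t'<t_1-\delta$;
\item[(iii)] the Hessians of the functions touching $\tilde\Phi$ from above are uniformly bounded from below at the contact points.
\end{itemize}
\end{proposition}

\begin{proof}
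We may assume $t_0=0$ and $\sup\Phi<M$ with $M\ge1$. For $0\le w\le M$ set
\[
s(t,w)=\eta e^{Kt}(1+\kappa w^2).
\]
We shall choose $\kappa\le M^{-2}$ small, then $K$ large, then $\eta$ small. The constants $C$ below do not depend on these parameters. We have
\begin{equation}\label{s}
s_t=Ks,\quad s_{tt}=K^2s,\quad s_{tw}\ge0,\quad 0\le s_w\le2\kappa Ms,\quad s_{ww}\ge\kappa s .
\end{equation}
Let $\chi$ be smooth on $(-\eta/2,\infty)$, equal to $r^2/(2\eta^{3/2})$ for $r\ge-\eta/4$, with $\chi'<0$ for $r<0$ and $\chi\to\infty$ at $-\eta/2$.

\smallskip\noindent\emph{Step 1: definition of $\tilde\Phi$.} Put
\[
F(z,w)=\max_{z'}\big\{\Phi(z')-\A(z,z')-\chi(r)\big\},\qquad r=t'-t-s(t,w),
\]
the maximum being over $|x'-x|\le1$ and $-\eta/2<r\le\eta^{1/2}$. Taking $r=0$ and $z'$ on the trajectory through $z$ shows that $0\le F<M$. At a maximizer we thus have $\A,\chi\le M$. By \eqref{A2}, maximizers are interior and satisfy $|z'-z|<\delta$.

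Since $\Phi$ is a subsolution, \eqref{A1} gives $h:=\chi'(r)\ge0$ at a maximizer. Hence
\[
\tau=s+\eta^{3/2}h,\qquad 0\le h\le C\eta^{-3/4},
\]
and $hs\to0$ as $\eta\to0$. The maximizers stay in a region where the penalization has bounded derivatives. So $F$ is Lipschitz, and $\partial_wF=hs_w\in[0,\frac12]$ for almost every $w$.

We define $\tilde\Phi(z)$ as the unique solution of $w=F(z,w)$. It is Lipschitz and satisfies (i). Given $z'$, let $w=\Phi(z')$ and let $z$ be the point of the trajectory through $z'$ with $t+s(t,w)=t'$. Then $F(z,w)\ge w$, so $\tilde\Phi(z)\ge w$. This proves (ii).

\smallskip\noindent\emph{Step 2: first order.} Let $\psi$ touch $\tilde\Phi$ from above at $z$, and let $z'$ be a maximizer for $F(z,\psi(z))$. Near $z$ we have $\psi\ge F(\cdot,\psi)$. Put $\Theta=t+s(t,\psi)$. Then, for $(y,y')$ near $(z,z')$,
\[
G(y,y'):=\psi(y)+\A(y,y')+\chi\big(t(y')-\Theta(y)\big)\ge\Phi(y'),
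\]
with equality at $(z,z')$. In particular $d_yG=0$ and $d_y^2G\ge0$ there. With $\nu=1-hs_w\in[\frac12,1]$, the first relation reads
\[
\nu\,d\psi=-d_z\A+h(1+s_t)\,dt .
\]
The second one bounds $\nu\,d^2\psi$ from below by a constant depending on $\eta$, which is (iii). Let $q=\nabla\psi(z)$. From \eqref{A1} we get
\[
p=\nu q,\qquad H:=H[\psi](z)=\rho h\ge0,\qquad \rho=\frac{1+s_t}\nu+s_w|q|^2\ge1 .
\]
Put $N=X\psi=H+|q|^2$. By \eqref{A2}, $s|q|^2\le8M$. It follows that
\begin{equation}\label{rho}
\rho\le C,\qquad sN\le C,\qquad 0\le\rho-1-s_t\le4s_wN .
\end{equation}

\smallskip\noindent\emph{Step 3: second order.} We claim that there is a unit vector $e$ such that, with $Z'=X'+2i\sqrt h\,e$,
\begin{equation}\label{coupling}
d^2G[(a,Z')]+\partial_{X'}b(z')\cdot p'+2h\,Db(z')e\cdot e\ge0\qquad\forall a\in\mathbb C^{n+1}.
\end{equation}
Indeed, for $\sigma>0$ the function $a\mapsto d^2G[(a,a')]+\sigma|a|^2$ is minimal at a point $La'$ which depends linearly on $a'$. The function $y'\mapsto G(z+L(y'-z'),y')$ touches $\Phi$ from above at $z'$. There its spatial gradient is $p'$, its $H$ equals $h$, and its Hessian at $a'$ is at most $d^2G[(a,a')]+\sigma|a|^2$ for every $a$. We apply \eqref{Q} and let $\sigma\to0$ along a sequence for which $e$ converges.

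Now let $Z=X+2i\sqrt H\,e$. Then $N\le|Z\psi|\le2N$ and $\re Z\psi=N$. Set
\[
m=Z\Theta=1+s_t+s_wZ\psi .
\]
We take $a=Z/m$ in \eqref{coupling} and multiply by $|m|^2$. The term containing $\chi''$ vanishes, because $mZ't=Z\Theta$. The term containing $\chi'$ is $-h\,d^2\Theta[Z]$, and
\[
d^2\Theta[Z]\ge s_{tt}+s_{ww}N^2+s_w\,d^2\psi[Z].
\]
For the action, we write $Z=X_0+\xi$ and $mZ'=mX'+\xi'$, with
\[
\xi=2(q-p)+2i\sqrt{\rho h}\,e,\qquad \xi'=2im\sqrt h\,e,\qquad q-p=hs_wq .
\]
Since $\overline m\xi'$ is purely imaginary, \eqref{A4} gives
\[
d^2\A[(Z,mZ')]=d^2\A[(\xi,\xi')]+\big(\partial_Xb+2\partial_{q-p}b\big)(z)\cdot p-|m|^2\,\partial_{X'}b(z')\cdot p' .
\]
Comparing with \eqref{Q}, we obtain
\begin{equation}\label{key}
\nu Q[\psi]\ge h(s_{tt}+s_{ww}N^2)-d^2\A[(\xi,\xi')]-E,
\end{equation}
where
\[
E=2\partial_{q-p}b(z)\cdot p+2h\big(|m|^2Db(z')e\cdot e-\nu\rho\,Db(z)e\cdot e\big).
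\]

\smallskip\noindent\emph{Step 4: absorption.} By \eqref{rho} and \eqref{A2},
\[
|E|\le Ch\big(s_t+s_wN+\tau(1+|p|)\big),\qquad |\xi|^2+|\xi'|^2\le Ch .
\]
Moreover $|m-\sqrt\rho|\le\frac12s_t+s_t^2+4s_wN$ and $2hs_w|q|\le\sqrt h\,s_wN$. As $s_t$ is small with $\eta$, this yields
\[
|\xi'-\xi|^2\le h\big(\tfrac54s_t^2+Cs_w^2N^2\big).
\]
Finally, $\tau\ge s$ and $\tau(1+|p|)\le Cs(1+N+\eta^{1/2}N^2)$. We insert these bounds, \eqref{A3} and \eqref{s} in \eqref{key}:
\[
\nu Q[\psi]\ge hs\Big(\frac{K^2}4+(\kappa-C\kappa^2-C\eta^{1/2})N^2-C(1+K+N)\Big).
\]
The right-hand side is nonnegative for $\kappa$ small, then $K$ large, then $\eta$ small.
\end{proof}

\subsection{Piecewise smooth subsolutions}

Let $\K=J\times\T$, with $J$ a compact interval. A function on $\K$ is \emph{piecewise strict} if, near each point of $\K$, it is the maximum of $0$ and finitely many strict functions. This class contains $0$ and is stable under finite maxima.

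\begin{lemma}\label{perron}
Let $U>0$ be Lipschitz near $\K$. Assume that $H[\psi]\ge c$ and $Q[\psi]\ge c$, with a fixed $c>0$, whenever $\psi$ touches $U$ from above. Then $U$ is the pointwise supremum on $\K$ of the piecewise strict functions $\Psi<U$.
\end{lemma}

\begin{proof}
Call this supremum $W$. It is lower semicontinuous and $0\le W\le U$.

\smallskip\noindent$\bullet$ \emph{No strict $\psi$ touches $W$ from below, relative to $\K$, at a point $z'$ where $W<U$.} Otherwise, for $r$ small, $\phi=\psi-|z-z'|^4+r^4/2$ is strict and less than $U$ on $\overline B(z',r)\cap\K$, and less than $W$ on the sphere. By compactness, some piecewise strict $\Psi<U$ exceeds $\phi$ on the sphere. Replacing $\Psi$ by $\max(\Psi,\phi)$ in the ball gives a competitor which exceeds $W$ at $z'$. This is absurd.

\smallskip\noindent$\bullet$ Assume $\max_\K(U-W)>0$. We maximize $U(z)-W(z')-|z-z'|^2/(2\sigma)$ over $z'\in\K$ and $z$ in a compact neighbourhood of $\K$. As $U$ is Lipschitz, $|z-z'|=O(\sigma)$. For small $\sigma$, the point $z$ is therefore interior and $W(z')<U(z')$. The gradient $\zeta=(z-z')/\sigma$ is bounded. The corresponding value of $H$ is at least $c$ at $z$, and it changes by $O(\sigma)$ from $z$ to $z'$.

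Suppose that $t'$ is an endpoint of $J$. We add $-\frac c4|t-t'|+\Lambda(t-t')^2$, which is a polynomial on $J$, to the paraboloid touching $W$ from below at $z'$. The result still touches from below, and it is strict at $z'$ for $\Lambda$ large. This has been excluded, so $z'$ is interior.

We can now use the theorem on sums \cite[Theorem 3.2]{CIL}. It provides quadratic forms with
\[
Y[a]-Y'[a']\le3|a-a'|^2/\sigma\qquad\forall a,a',
\]
such that $(\zeta,Y)$ is a limit of jets of functions touching $U$ from above, and $(\zeta,Y')$ a limit of jets of functions touching $W$ from below. The contact points tend to $z$ and $z'$, and the values converge too. Hence $Q\ge c$ for the first jet and $Q\le0$ for the second.

For a given $e$, the two vectors $Z$ in \eqref{Q} differ by $O(\sigma)$, because $H$ stays away from zero. So do the lower order terms. Thus $c\le O(\sigma)$, a contradiction.
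\end{proof}

For $r\ge0$, let $\U(T,r,\omega)$ be the set of fields $b$ which admit, for some $t_*<0$, a piecewise strict $\Psi$ on $[t_*,T]\times\T$ with
\begin{equation}\label{U}
\max_x\Psi(t_*,x)-\max_{[t_*,T]\times\overline\omega}\Psi>r .
\end{equation}
This set is open in $\B$, since $\Psi$ involves finitely many strict functions on compact sets.

\begin{proposition}\label{approx}
If $0\le r<R_b(T)$, then $b$ is in the closure of $\U(T,r,\omega)$.
\end{proposition}

\begin{proof}
Take $\Phi\in\mathcal S_b(T)$ with $\liminf_{t\downarrow0}\max_x\Phi>r$. We apply \eqref{scaling} around $t=T/2$, with $\ell<1$ close to $1$. This changes $b$ as little as we wish. We may then assume that $\Phi$ is defined on a neighbourhood of $[t',T]\times\T$, and that $\Phi(z')>r$ at some point with $t'<0$.

By Lemma \ref{barrier}, $\Phi\le C\dist(x,\omega)$ on a smaller neighbourhood. Proposition \ref{reg} gives a Lipschitz subsolution $\tilde\Phi$ which is at most $C\delta$ on $\overline\omega$, and at least $\Phi(z')-\delta$ at some point with $t_*<0$.

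Adding a function $g(t)$ to $\psi$ increases $H$ by $g'$ and $Q$ by $g''+2\lambda_+(DV)g'$. By (iii), $U=\tilde\Phi+\sigma e^{\Lambda t}$ satisfies the assumptions of Lemma \ref{perron} for $\Lambda$ large and every $\sigma>0$. We choose $\delta$ small, then $\sigma$ small, and the lemma gives \eqref{U}.
\end{proof}

\section{Carleman inequality and its converse}

\subsection{From solutions to subsolutions}

We shall use the identity
\begin{equation}\label{conj}
\e\,e^{-\psi/\e}P(e^{\psi/\e}w)=\e^2\Delta w+H[\psi]w+\e Xw+\e(\Delta\psi)w .
\end{equation}

\begin{lemma}\label{carleman}
Assume that $H[\psi]<0$ or $Q[\psi]<0$ at $z_0$. There is a ball $B$ centred at $z_0$ such that, for small $\e$ and uniformly for fields close to $b$,
\[
\|e^{-\psi/\e}\varphi\|_{L^2}\lesssim\e^{1/2}\|e^{-\psi/\e}P\varphi\|_{L^2}\qquad\forall\varphi\in C_c^\infty(B).
\]
\end{lemma}

\begin{proof}
In both cases there is a constant $\Lambda>\lambda_+(DV)$ with $XH+2\Lambda H<0$ at $z_0$. These inequalities persist on a ball $B$. Set
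\[
P_1=\e^2\Delta+H,\qquad P_2=X+\tfrac12\dv V-\Lambda .
\]
Then \eqref{conj} equals $P_1w+\e P_2w+O(\e)w$. Integrations by parts give
\[
2(P_1w,P_2w)=\int\Big(-XH-2\Lambda H+\frac{\e^2}2\Delta\dv V\Big)w^2
+2\e^2\int\big(\Lambda|\nabla w|^2-DV\nabla w\cdot\nabla w\big)\ge c\|w\|^2 .
\]
Hence $\|P_1w+\e P_2w\|^2\ge c\e\|w\|^2$, which absorbs the remainder.
\end{proof}

\begin{proposition}\label{profile}
Let $b_j\to b$, $\e_j\to0$, and let $\omega'\supset\omega$ be open. Let $\varphi_j$ be smooth solutions of the corresponding systems $(S')$ with $\|\varphi_j\|_{L^2((0,T)\times\omega')}\le1$. Then the \emph{profile}
\[
\Phi(z)=\limsup_{j\to\infty,\ y\to z}\e_j\log^+|\varphi_j(y)|
\]
belongs to $\mathcal S_b(T)$ and vanishes on $(0,T)\times\omega'$. For $0<t<T$,
\begin{equation}\label{mx}
\max_x\Phi(t,x)\ge\limsup_j\e_j\log\|\varphi_j(0)\|_{L^2}.
\end{equation}
\end{proposition}

\begin{proof}
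The vanishing on $\omega'$ follows from \eqref{interior}. By the maximum principle, $m_j(t)=\e_j\log^+\|\varphi_j(t)\|_\infty$ is nondecreasing, which gives \eqref{mx}.

\smallskip\noindent$\bullet$ \emph{A locally bounded profile is a subsolution.} Let $\psi$ touch $\Phi$ from above at $z_0$. Adding $|z-z_0|^4$, we may assume that the contact is isolated. If $\Phi(z_0)=0$, then $\psi$ has a local minimum, so $H=0$ and $Q=d^2\psi[X]\ge0$.

Let $\Phi(z_0)>0$, and suppose that $H<0$ or $Q<0$. We apply Lemma \ref{carleman} to $\chi\varphi_j$, where $\chi$ is a cut-off equal to $1$ near $z_0$. Near the support of $d\chi$ we have $\Phi\le\psi-c$. By \eqref{interior}, $e^{-\psi/\e_j}[P,\chi]\varphi_j$ is exponentially small. Then so is $e^{-\psi/\e_j}\varphi_j$ near $z_0$, first in $L^2$ and then pointwise. This contradicts $\Phi(z_0)=\psi(z_0)>0$.

\smallskip\noindent$\bullet$ \emph{The functions $(T-t)m_j(t)$ are bounded on $[T/2,T]$.} This will finish the proof. Suppose that their maxima, reached at $t_j$, tend to infinity along a subsequence. Put $\ell_j=m_j(t_j)$. Then $\ell_j\to\infty$ and $\ell_j(T-t_j)\to\infty$.

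The functions $\varphi_j(t_j+t/\ell_j,x)$ solve $(S')$ on intervals which exhaust $\R$. Their viscosities are $\e_j/\ell_j$ and their fields tend to $0$. Their profile $\hat\Phi$ is at most $1$: for $t\le0$ by monotonicity, and for $t>0$ because
\[
\frac{m_j(t_j+t/\ell_j)}{\ell_j}\le\frac{T-t_j}{T-t_j-t/\ell_j}\longrightarrow1 .
\]
Also $\max_x\hat\Phi(0,x)=1$. Their observation is at most $\ell_j^{1/2}\le(\e_j/\ell_j)^{-1/2}$, so $\hat\Phi$ vanishes on $\R\times\omega$ by \eqref{interior}. By the first point, $\hat\Phi$ is a subsolution for the zero field. This contradicts Lemma \ref{barrier}.
\end{proof}

\subsection{From subsolutions to solutions}

\begin{lemma}\label{phase}
Let $b$ be entire and let $\phi$ be strict at $z_0$. There is a holomorphic solution of
\begin{equation}\label{eik}
S_t+b\cdot\nabla S+\nabla S\cdot\nabla S=0
\end{equation}
near $z_0$ such that $\re S(z_0)=\phi(z_0)$ and $\re S\le\phi-c|z-z_0|^2$ at real points. The neighbourhood, the constant $c>0$ and the bounds on $S$ are uniform when $z_0$ ranges over a compact set on which $\phi$ is strict.
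\end{lemma}

\begin{proof}
Write $H,Q$ for the values associated with $\phi$ at $z_0$. Choose $\xi\in\R^n$ with $|\xi|^2=H$ and $DV\xi\cdot\xi=\lambda_+(DV)H$. Choose a real symmetric matrix $B$ with $2B\xi=\nabla H[\phi](z_0)$, and put $\sigma=Q/(8H)$. These data can be taken uniformly bounded. We solve \eqref{eik} by complex characteristics, with
\[
S(t_0,x_0+y)=\phi(z_0)+(\nabla\phi(z_0)+i\xi)\cdot y+\tfrac12(D^2\phi(z_0)-\sigma I+iB)y\cdot y .
\]
Let $\phi'=\re S$, with associated fields $V'$ and $X'$. Equation \eqref{eik} says that $H[\phi']=|\nabla\im S|^2$ and $X'\im S=0$. So $\phi$ and $\phi'$ agree to first order at $z_0$, and
\[
X'H[\phi']=-2DV'\,\nabla\im S\cdot\nabla\im S .
\]
The form $Y=d^2(\phi-\phi')(z_0)$ equals $\sigma I$ on $\R^n$. By \eqref{dH}, $Y(a,X)=\partial_a(H[\phi]-H[\phi'])$. This is zero for $a\in\R^n$, by the choice of $B$. For $a=X$ it equals $Q-4\sigma H=Q/2$. Thus $Y$ is uniformly positive definite.
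\end{proof}

In the next statement, $\omega$ need not be smooth.

\begin{proposition}\label{lower}
If $b\in\U(T,r,\omega)$, then $\displaystyle\limsup_{(b',\e)\to(b,0)}\e\log C_{obs}(b',\e,T,\omega)\ge r$.
\end{proposition}

\begin{proof}
The left-hand side is upper semicontinuous in $b$, and $\U(T,r,\omega)$ is open. We may therefore assume that $b$ is entire. Let $\Psi$ satisfy \eqref{U} on $\K=[t_*,T]\times\T$, and let $z_*$ maximize $\Psi$ on $\{t=t_*\}$. Fix $0<\delta<\Psi(z_*)/3$ and put $E=\{\Psi\ge\delta/2\}$.

\smallskip\noindent\emph{Step 1: approximate solutions.} By Lemma \ref{phase} and compactness, there are $\rho,c>0$ with the following property. Each $z_0\in E$ has a phase $S$ such that $\re S(z_0)=\Psi(z_0)$ and $\re S\le\Psi-c|z-z_0|^2$ on $\overline B(z_0,2\rho)\cap\K$. These phases and $\Psi$ are uniformly Lipschitz. Choosing a fine enough finite net $(z_j)$ of $E$, we obtain on $E$
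\[
\Psi-\min(\delta,c\rho^2/2)\le\Psi_1\le\Psi,\qquad
\Psi_1(z):=\max\{\re S_j(z):\ |z-z_j|\le2\rho\}.
\]
The indices with $|z-z_j|\ge\rho$ satisfy $\re S_j\le\Psi_1-c\rho^2/2$. In particular they never realize the maximum, and $\Psi_1$ is Lipschitz on $E$.

For $|\alpha|\le2$ and an integer $N$, let
\[
\theta_{j\alpha}=e^{S_j/\e}\sum_{k=0}^N\e^ka_{j\alpha k},\qquad
\big(\partial_t+(b+2\nabla S_j)\cdot\nabla+\Delta S_j\big)a_{j\alpha k}=-\Delta a_{j\alpha,k-1}.
\]
Here $a_{j\alpha,-1}=0$. At $t=t_j$ we prescribe $a_{j\alpha0}=(x-x_j)^\alpha$, and $a_{j\alpha k}=0$ for $k\ge1$. These equations are solved along the complex characteristics, on a domain independent of $k$. We may have chosen $\rho$ so small that this domain contains $\overline B(z_j,2\rho)$, and that at each point of this ball the spatial $2$-jets of the $a_{j\alpha0}$ form a basis of the complex $2$-jets.

Take $\chi_j\in C_c^\infty(B(z_j,2\rho))$ equal to $1$ on $B(z_j,\rho)$. For complex numbers $|c_{j\alpha}|\le1$, set
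\[
\theta=\re\sum_{j,\alpha}c_{j\alpha}\chi_j\theta_{j\alpha},\qquad f=P\theta .
\]
On $\K$ we have $|\theta|+|f|\lesssim e^{\Psi/\e}$. On $E$, for all derivatives in $z$,
\begin{equation}\label{wkb}
|\partial^\beta\theta|\lesssim\e^{-|\beta|}e^{\Psi_1/\e},\qquad
|\partial^\beta f|\lesssim\e^{N-|\beta|}e^{\Psi_1/\e}.
\end{equation}
The first bound persists within distance $\e$ of a point of $E$, with $\Psi_1$ evaluated at that point.

\smallskip\noindent\emph{Step 2: choice of the coefficients.} Let $A=6n+9$. We claim that, for small $\e$, one can arrange
\begin{equation}\label{nondeg}
|(\nabla\theta,D^2\theta)|\ge\e^Ae^{\Psi_1/\e}\ \text{ on }E,\qquad
|\theta(z_*)|\ge\e^Ae^{\Psi_1(z_*)/\e}.
\end{equation}
Take the $c_{j\alpha}$ independent and uniformly distributed in the unit disc. Fix $z\in E$ and an index $j$ realizing $\Psi_1(z)$. With the other coefficients frozen, the spatial $2$-jet of $\theta$ at $z$, divided by $e^{\Psi_1(z)/\e}$, is a real affine function of $(c_{j\alpha})_\alpha$. Its linear part has a right inverse of norm $O(\e^{-2})$.

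The vector $(\nabla\theta,D^2\theta)$ has $n(n+3)/2\ge n+2$ independent components; this is where we need $n\ge2$. So the probability that its norm is at most $2\e^Ae^{\Psi_1(z)/\e}$ is $O(\e^{(A-2)(n+2)})$.

We apply this at the $O(\e^{-(A+4)(n+1)})$ points of an $\e^{A+4}$-net of $E$. The total probability is $O(\e)$. Outside this event, \eqref{wkb} extends the lower bound from the net to $E$. In the same way, the second condition in \eqref{nondeg} fails with probability $O(\e^{A-2})$. The claim follows.

\smallskip\noindent\emph{Step 3: absorption of the error in the field.} We would like to divide $f$ by $\nabla\theta$. To do so we first correct $\theta$, without changing its critical points. Let $\chi$ be a cut-off on $\K$, equal to $1$ on $\{\Psi\ge\delta\}$ and supported in $\{\Psi>\delta/2\}$. Set
\[
g=\frac{\chi f}{|\nabla\theta|^2+|D^2\theta|^2},\qquad w=\theta-\frac g{2\e}|\nabla\theta|^2 .
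\]
We have $P|\nabla\theta|^2=2\e|D^2\theta|^2+2\nabla\theta\cdot P\nabla\theta$. A direct computation then gives
\[
Pw=(1-\chi)f+Y\cdot\nabla\theta,\qquad\nabla w=(I-M)\nabla\theta,
\]
where
\[
Y=g\nabla\theta-\frac1{2\e}\big((Pg)\nabla\theta+4\e D^2\theta\,\nabla g+2gP\nabla\theta\big),\qquad
M=\frac1{2\e}\big(\nabla g\otimes\nabla\theta+2gD^2\theta\big).
\]
The exponential factors cancel in $Y$ and $M$. By \eqref{wkb} and \eqref{nondeg}, both are $O(\e^{N-C_k})$ in $C^k(\K)$, with $C_k$ independent of $N$. Given $k$, we fix $N$ large. Then
\[
b'=b-(I-M^{\mathsf T})^{-1}Y
\]
tends to $b$ in $C^k(\K)$ as $\e\to0$. We extend $b'-b$ to a smooth field on $\R\times\T$ which is small in $C^k$. The operator $P'$ associated with $b'$ satisfies
\[
P'w=(1-\chi)f=O(e^{\delta/\e})\quad\text{on }\K .
\]

\smallskip\noindent\emph{Step 4: conclusion.} Let $P'\varphi=0$ with $\varphi(T)=w(T)$. By \eqref{energy}, $|\varphi-w|\lesssim e^{\delta/\e}$ on $\K$. Also $w=\theta$ outside $E$, and $|w-\theta|\lesssim\e^{N-C}e^{\Psi_1/\e}$ on $E$. Hence
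\[
\|\varphi\|_{L^2((0,T)\times\omega)}\lesssim\exp\frac{\max_{[t_*,T]\times\overline\omega}\Psi+\delta}\e,\qquad
|\varphi(z_*)|\gtrsim\e^Ae^{(\Psi(z_*)-\delta)/\e}.
\]
As $t_*<0$, \eqref{interior} and \eqref{energy} give $|\varphi(z_*)|\lesssim\e^{-(n+1)/2}\|\varphi(0)\|_{L^2}$. Thus $\e\log C_{obs}(b',\e,T,\omega)\ge r-2\delta-o(1)$. Since $k$ and $\delta$ are arbitrary, the result follows.
\end{proof}

\section{Observability and control}

\subsection{Propagation and proof of Theorem \ref{gap}}

Let $\mathcal O$ be the set of points $(t,x)$, $t>0$, whose trajectory avoids $\overline\omega$ on $[0,t]$. It is open, and $T_0(b)$ is the supremum of $t$ on $\mathcal O$.

\begin{lemma}\label{tube}
If a continuous $\Phi\in\mathcal S_b(T)$ is positive at a point $z_1\in\mathcal O$, then $R_b(T)>0$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the trajectory through $z_1$. Put $y=x-\gamma(t)$ and $\phi=\delta e^{Kt}-|y|^2$ for $0\le t\le t_1$. Then $H[\phi]=K\delta e^{Kt}+\Gamma(t,y)$, where $\Gamma$ is smooth, independent of $K$ and $\delta$, and vanishes to second order at $y=0$. Also $Xy=O(|y|)$. On $\{\phi\ge0\}$ we therefore have
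\[
H[\phi]=\delta e^{Kt}(K+O(1)),\qquad Q[\phi]=\delta e^{Kt}(K^2+O(K)).
\]
So $\phi$ is strict there for $K$ large. For $\delta$ small, the tube $\{\phi\ge0\}$ avoids $\overline\omega$, and $\phi<\Phi$ on it for $t$ near $t_1$. Replacing $\Phi$ by $\max(\Phi,\phi)$ in the tube gives an element of $\mathcal S_b(T)$. Hence $R_b(T)\ge\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
\noindent$\bullet$ There is $\rho\in(0,1)$ such that every point outside $\overline\omega$ lies in an open ball $B(x_0,\rho)$ disjoint from $\omega$. For $t\le1$ and small $\sigma>0$, put
\[
\phi=\beta\alpha-g,\qquad\alpha=\rho^2-|x-x_0|^2,\qquad\beta=\sigma e^t,\qquad g=\sigma^3t^2 .
\]
The set $\{\phi\ge0\}$ is compact. Let $Y=\beta\alpha+\beta^2|\nabla\alpha|^2$. For the zero field we compute
\[
H[\phi]=Y-g',\qquad Q[\phi]=Y+(3-8\beta)\beta^2|\nabla\alpha|^2-g''-8\beta H[\phi].
\]
On $\{\phi\ge0\}$ we have $Y\ge g$ and $Y\ge\rho^2\beta^2$. The first bound gives $|g'|,g''\le Y/5$ for $t\le-10$. The second gives the same for $-10\le t\le1$, if $\sigma$ is small. Hence $\phi$ is strict on $\{\phi\ge0\}$ for the zero field, and so for every field which is small in $C^1$.

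By \eqref{scaling}, $\ell\phi(\ell(t-t_1),x)$ is then strict for $b$ where it is nonnegative, provided $\ell$ is large. One can take the same $\ell$ for all $x_0$ and all $t_1$ in a bounded set. The positive part of this function belongs to $\mathcal S_b(t_1+1/\ell)$ and is positive on $\{t_1\}\times B(x_0,\rho)$.

Lemma \ref{tube} now gives $R_b(t_1+1/\ell)>0$ for every $(t_1,x_1)\in\mathcal O$. Thus $T_*\ge T_0$, and $T_*\ge T_0+1/\ell$ if $T_0<\infty$. The generic statement follows from Theorem \ref{main}, proved below.

\smallskip\noindent$\bullet$ Assume that $\varrho$ exists, and let $\Phi\in\mathcal S_b(T)$ with $T>2$. By Lemma \ref{barrier}, $\Phi(T-1,\cdot)$ is bounded independently of $T$ and $\Phi$. We can thus choose $\delta$ and $C$, independent of $T$, such that
\[
\psi=\delta\big(\varrho+(t-T)/2\big)+C
\]
satisfies $H[\psi]<0$ outside $\omega$ and $\psi\ge\Phi$ at $t=T-1$.

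For $\sigma>0$, the positive function $\psi_\sigma=\sigma\log(1+e^{\psi/\sigma})+\sigma/t$ also has $H<0$ outside $\omega$. So $\Phi-\psi_\sigma$ has no positive maximum on $(0,T-1]\times\T$. Letting $\sigma\to0$, we get $\Phi\le\max(\psi,0)$. For large $T$ this vanishes near $t=0$, and $R_b(T)=0$.
\end{proof}

\subsection{Dissipation and uniform observability}

\begin{proposition}\label{bounded}
For every $b\in\B$, $T_{unif}(b)\le T_*(b)$.
\end{proposition}

\begin{proof}
Let $T_*<T_1<T$ and let $\omega'\supset\overline\omega$ be open. Suppose that the cost is unbounded. Then there are $\e_j\to0$ and solutions with
\[
\|\varphi_j(0)\|_{L^2}=1,\qquad\|\varphi_j\|_{L^2((0,T)\times\omega')}\to0 .
\]
Let $\Phi$ be their profile. We know that $T_0\le T_*<T_1$.

\smallskip\noindent$\bullet$ \emph{The profile vanishes on $\mathcal O$.} Otherwise, since $\Phi=0$ on $\omega'$, Proposition \ref{reg} yields a continuous element of $\mathcal S_b(T_1)$ which is positive at a point of $\mathcal O$. Lemma \ref{tube} then contradicts $R_b(T_1)=0$. So $\Phi=0$ on the open set $\mathcal O'=\mathcal O\cup((0,T)\times\omega')$.

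\smallskip\noindent$\bullet$ Fix $t_0\in(0,T_1)$ so small that $\{t_0\}\times\T\subset\mathcal O'$, and let $x_0\in\T$. The trajectory from $(t_0,x_0)$ stays in $\mathcal O'$ up to a time $t_1\in[t_0,T_1)$ at which it lies in $\omega'$.

We choose $a>0$ and a smooth $\varrho\ge0$ which is constant along trajectories and vanishes near $(t_0,x_0)$. We take the tube $\{\varrho\le2\}$ so thin that it lies in $\mathcal O'$ for $t_0\le t\le t_1+a$, and in $\omega'$ for $t_1\le t\le t_1+a$. For small $\delta$, the weight $\psi=\delta e^{-t}\varrho^2$ satisfies
\[
H[\psi]=-\psi\big(1-4\delta e^{-t}|\nabla\varrho|^2\big)\le0 .
\]
Let $\chi=1$ on $[0,1]$, with support in $[0,2)$, and put $w_j=e^{-\psi/\e_j}\chi(\varrho)\varphi_j$. On the tube, $\varphi_j$ and $\nabla\varphi_j$ are subexponential. So $e^{-\psi/\e_j}[P,\chi(\varrho)]\varphi_j$ is exponentially small. Multiplying \eqref{conj} by $w_j/\e_j$ and integrating in $x$, we obtain
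\[
\frac d{dt}\|w_j\|_{L^2}^2\ge-C\|w_j\|_{L^2}^2-e^{-c/\e_j}.
\]
By Gronwall's lemma,
\[
\|w_j(t_0)\|_{L^2}^2\lesssim\int_{t_1}^{t_1+a}\|w_j\|_{L^2}^2\,dt+e^{-c/\e_j}\longrightarrow0 .
\]
Thus $\varphi_j(t_0)\to0$ in $L^2$ near each $x_0$, hence on $\T$. By \eqref{energy}, $\varphi_j(0)\to0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\noindent$\bullet$ Proposition \ref{profile} gives the inequality $\le$ in \eqref{rate}. The left-hand side of \eqref{rate} is nonnegative and upper semicontinuous in $b$, so Propositions \ref{approx} and \ref{lower} give the inequality $\ge$. Together with Proposition \ref{bounded}, this proves the first point.

\smallskip\noindent$\bullet$ For fixed $T$ and $\omega$, the functions
\[
f_j(b)=\sup_{\e<1/j}\e\log C_{obs}(b,\e,T,\omega)
\]
are lower semicontinuous on $\B$. By Baire's theorem, a generic $b$ is a continuity point of all of them, with values in $(-\infty,+\infty]$. At such a point, the upper limit as $(b',\e)\to(b,0)$ equals $\inf_jf_j(b)$, which is the upper limit as $\e\to0$ with $b$ fixed. This proves the second point.

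\smallskip\noindent$\bullet$ Let $\omega_k$ be the $1/k$-neighbourhood of $\omega$. A generic $b$ has the continuity property above for all rational $T$ and all $\omega_k$. It also avoids the boundaries of the open sets $\U(T,0,\omega)$, $T$ rational, since these boundaries are closed and nowhere dense.

Take such a $b$ and a rational $T<T_*(b)$. Proposition \ref{approx} gives $b\in\U(T,0,\omega)$. As $\Psi$ is continuous in \eqref{U}, we have $b\in\U(T,r,\omega_k)$ for some $r>0$ and some $k$. By Proposition \ref{lower},
\[
\limsup_{\e\to0}\e\log C_{obs}(b,\e,T,\omega_k)\ge r .
\]
The cost is nonincreasing in $T$, so the third point follows.\qed

\subsection{Proof of Theorem \ref{rough}}

By monotonicity, it suffices to treat $T\in\mathbb N$ and $\omega=\T\setminus\overline B$, with $B=B(x_0,\rho)$ in a countable family of small balls. The set
\[
\big\{b\in\B_\mu:\ \sup_{\e<1/j}\e\log C_{obs}(b,\e,T,\omega)>j\big\}
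\]
is open, and we must show that it is dense. In view of \eqref{rate}, it is enough to approximate a given $b\in\B$, in $\B_\mu$, by smooth fields $b_k$ with $R_{b_k}(T)>j$.

On $[0,T]\times\overline B$, let $\phi=j+2+\Lambda_0t-a|x-x_0|^2$. Choose $\Lambda_0$ such that $H[\phi]\ge\Lambda_0-|b|^2/4\ge1$, and then $a$ such that $\phi\le-1$ on $\partial B$. Let $H,V,X$ refer to $\phi$ and $b$. Put $\sigma=\Lambda t+x_1$, with $\Lambda$ so large that $X\sigma\ge1$, and $\vartheta=\partial_{x_2}\phi/X\sigma$. For integers $k$ we define
\[
b_k=b+\frac Kk\sin(k\sigma)\,e_2,\qquad
\phi_k=\phi+\frac1{k^2}\Big(K\vartheta\cos k\sigma+\frac A4\cos2k\sigma\Big),
\]
where $e_2$ is the second basis vector. We have $\dv b_k=\dv b$. By concavity of $\mu$, $\|b_k-b\|_{C^\mu}\le Ck^{-1}/\mu(k^{-1})\to0$.

Write $H_k,V_k,X_k,Q_k$ for the quantities associated with $\phi_k$ and $b_k$. The terms in $k^{-1}\sin k\sigma$ cancel in $H_k$, by the choice of $\vartheta$. For unit vectors $\xi$, and up to errors $O(1/k)$, we find
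\begin{gather*}
H_k=H,\qquad X_kH_k=XH-A(X\sigma)^2\cos2k\sigma,\\
DV_k\,\xi\cdot\xi=DV\xi\cdot\xi+K\cos(k\sigma)\,\xi_1(\xi_2-2\vartheta\xi_1)-2A\cos(2k\sigma)\,\xi_1^2 .
\end{gather*}
Where $\cos2k\sigma\le-\frac12$, the choice $\xi=e_2$ gives $Q_k\ge A/2-C+O(1/k)$, with $C$ independent of $A$ and $K$. We fix $A$ large. Elsewhere $|\cos k\sigma|\ge\frac12$. The form $\xi_1(\xi_2-2\vartheta\xi_1)$ takes both signs, uniformly, so $Q_k\ge cK-C_A+O(1/k)$. We fix $K$ large.

Then $\phi_k$ is strict for $b_k$ when $k$ is large. Its positive part, extended by zero, belongs to $\mathcal S_{b_k}(T)$. Hence $R_{b_k}(T)\ge j+1$.\qed

\section*{Conclusion and open problems}

For generic flows, Carleman estimates do give the minimal time, but this time is not the inviscid one. Our formula is variational, and we have not evaluated it in closed form, even for a uniform flow across a strip.

The perturbations in Proposition \ref{lower} depend on time and need not be divergence free. We do not know whether the formula is also generic among steady or incompressible fields. The case $n=1$ is not covered either. Finally, an uncontrolled boundary, such as the artificial one of \cite{CoG}, would require a boundary condition in the obstacle problem.

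\appendix
\section{On the action}

We prove the smoothness of $\A$ and \eqref{A1}--\eqref{A3}, for times in a bounded interval. A minimizer exists by the direct method. With $\pi=(\dot\gamma-b)/2$, it solves
\[
\dot\gamma=b+2\pi,\qquad\dot\pi=-(Db)^{\mathsf T}\pi .
\]
Hence $\pi=(I+O(\tau))\pi(t)$ on $[t,t']$, and
\[
x'-x=2\tau(I+O(\tau))\pi(t)+O(\tau).
\]
In particular $|\pi(t)|\le C/\tau$. On this ball of initial momenta, the linearized system shows that $\pi(t)\mapsto\gamma(t')$ has derivative $2\tau(I+O(\tau))$. For small $\tau$ it is thus a diffeomorphism onto its image. So the minimizer is unique and depends smoothly on $(z,z')$.

The first variation formula gives $p=\pi(t)$, $p'=\pi(t')$ and \eqref{A1}. The bounds \eqref{A2} follow from $\A=\int|\pi|^2$ and the expression for $x'-x$.

For real $\xi,\xi'$, let $\Xi$ be the affine path from $\xi$ to $\xi'$ on $[t,t']$. Using $\gamma+\sigma\Xi$ as a competitor and expanding to second order in $\sigma$, we get
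\[
d^2\A[(\xi,\xi')]\le\int_t^{t'}\Big(\frac12|\dot\Xi-Db\,\Xi|^2-\pi\cdot D^2b[\Xi]\Big).
\]
Young's inequality gives \eqref{A3}. The complex case follows by adding real and imaginary parts.

\end{document}
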